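\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\End}{\operatorname{End}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{define}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Residues and the Poincar\'e Problem\\ for Rational First Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that one can decide whether a polynomial vector field in the plane has a rational first integral. This answers a question raised by Poincar\'e in 1891. The result extends to all derivations of function fields in two variables and to integrable Pfaff equations in any number of variables. We bound the degree of a first integral explicitly in terms of the residues at the singular points, except when an algebraic integrating factor of explicitly bounded degree reduces the equation to a single logarithm or elliptic integral. The main tool is an inequality showing that residues control the variance of the multiplicities in each fiber of a first integral.
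\end{abstract}

\section{Introduction}\label{SECT:intro}
Residues decide whether a rational function has a rational antiderivative. Chen and Singer~\cite{ChenSinger} showed that residues and their discrete analogues also decide the existence of telescopers in $k(t,x)$. Related questions have been studied for algebraic functions, differential forms and more variables~\cite{CKS,CCW,CDFW}. The derivation in~\cite{ChenSinger} is the partial derivative $D_x$. Its field of constants $k(t)$, which contains the coefficients of the telescopers, is known in advance. For a general derivation of $k(t,x)$, finding the constants is itself an old problem. In this paper we use residues to solve it.

Two simple cases show what to expect. Let $k$ be algebraically closed of characteristic zero. A \emph{first integral} of a derivation $D$ is a rational function $h\notin k$ with $D(h)=0$. For $a\in k(t)$, the derivation $D_t+aD_x$ has a first integral exactly when all residues of $a$ vanish. The derivation $D_t+axD_x$ has one exactly when $a=\sum_i r_i/(t-c_i)$ with all $r_i\in\bQ$. One can then take
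\[h=x^N\prod_i(t-c_i)^{-Nr_i},\]
where $N$ is a common denominator of the $r_i$. The degree of $h$ thus depends on the residues and not only on the degree of $a$. If $a$ is an algebraic function, the residues no longer suffice, and one must also decide whether an abelian integral reduces to a logarithm. We shall see that the general case needs only one further ingredient, the reduction of abelian integrals to elliptic ones. The problem we solve is the following.

\begin{center}
\begin{minipage}[t]{10cm}
\underline{Existence Problem for First Integrals.}\,\,
{\it Given a finitely generated field $\cK$ of transcendence degree two over $k$ and a nonzero $k$-derivation $D$ of $\cK$, decide whether there is an $h\in\cK\setminus k$ with $D(h)=0$, and find one if it exists.}
\end{minipage}
\end{center}

For $D=PD_t+QD_x$ with $P,Q\in k[t,x]$, this is the question of Poincar\'e~\cite{Poincare}, also studied by Painlev\'e~\cite{Painleve}. First integrals of a prescribed degree can be found efficiently~\cite{BCCW}, so the difficulty is to know when to stop searching. The same difficulty arises in the Prelle--Singer procedure~\cite{PrelleSinger}.

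Cerveau and Lins Neto~\cite{CLN} bounded the degree of nodal invariant curves, and Carnicer~\cite{Carnicer} that of invariant curves that avoid the dicritical singular points. Galindo and Monserrat~\cite{GM} solved the problem when there is only one dicritical divisor. Pereira~\cite{Pereira} and Pereira and Svaldi~\cite{PS} obtained bounds that depend on the genus of the unknown integral curves. Cousin, Lins Neto and Pereira~\cite{CLP} bounded integrating factors of Liouvillian integrable equations that have \emph{no} rational first integral. On the negative side, Lins Neto~\cite{LinsNeto} constructed families with fixed degree and fixed local types of singular points whose first integrals have unbounded degree. We know of no earlier decision procedure for the general case.

We show that the degree can escape a bound in terms of local data only for a very special reason. Let $P,Q$ be coprime, and let $d\leq\max(\deg P,\deg Q)$ be the number of tangencies of $D$ with a general line. We attach to $D$ a computable integer $\beta$, the total residue of its resolved singular points. If $D$ has a first integral, then by Theorem~\ref{THM:bound} either it has one of degree at most
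\[84(d+2)+1764\,d\beta,\]
or there is an $R\in k(t,x)$ of degree at most $12(d+2)+2016\,d\beta$ such that $R^{1/12}(Q\,dt-P\,dx)$ is the pullback of an invariant differential on the multiplicative group or on an elliptic curve. Both alternatives can be tested, and this solves the problem (Theorem~\ref{THM:decide}).

The new step is Proposition~\ref{PROP:variance}. Its proof applies the Hodge index theorem to all differences of points in which a line meets the generic integral curve. This amounts to the positivity of N\'eron--Tate heights. Averaging that positivity over differences of points is familiar in Diophantine geometry, see for example~\cite{HS}. Our inequality was suggested by those of Zhang~\cite{Zhang} and Moriwaki~\cite{Moriwaki}, in which a fiber that splits into two large parts makes a large contribution. The proof given here does not use their results.

The paper has three further sections. Section~\ref{SECT:residues} introduces the residues and proves the inequality. Section~\ref{SECT:closed} treats the differentials that occur in the second alternative. Section~\ref{SECT:integrals} contains the degree bound, the decision procedure and its extension to more variables. The Appendix proves a proposition on abelian integrals stated in Section~\ref{SECT:closed}.

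\section{Residues}\label{SECT:residues}
In statements about algorithms, $k$ is the algebraic closure of an explicitly given finitely generated field of characteristic zero, for instance $k=\overline{\bQ}$. In proofs we embed $k$ in $\bC$, and geometric statements are made over $\bC$. Our reference for foliations is~\cite[Chapters 1--3]{Brunella}.

\subsection{The total residue}\label{SUBSECT:total}
Let $t,x$ be a transcendence basis of $\cK$ and put $\omega=D(x)\,dt-D(t)\,dx$. Then $D(h)=0$ if and only if $dh\wedge\omega=0$. On any smooth projective model $X$ of $\cK$, the equation $\omega=0$ defines a foliation $\cF$. Locally $\omega=a\omega_0$, where $a$ is a rational function and $\omega_0$ is a regular form with isolated zeros. These zeros are the \emph{singular points} of $\cF$. The functions $a$ define a divisor $\dv\omega$, and we set
\[N_\cF=-\dv\omega,\qquad K_\cF=K_X+N_\cF.\]
Away from the singular points, the line bundle of $K_\cF$ is $\Omega^1_X/\mathcal{O}_X\omega_0$, the cotangent bundle of the leaves.

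A singular point is \emph{reduced} if the linear part of the vector field dual to $\omega_0$ has eigenvalues $\lambda_1\neq0$ and $\lambda_2$ with $\lambda_2/\lambda_1\notin\bQ_{>0}$. At most two invariant branches of curves pass through a reduced singular point, and they are smooth and transversal. By Seidenberg's theorem~\cite{Seidenberg}, the process of blowing up the nonreduced singular points stops after finitely many steps.

We fix a smooth projective model $X_0\subset\bP^r$ of $\cK$. From now on $X\to X_0$ is the result of this process, so that all singular points of $\cF$ on $X$ are reduced. Let $L$ be the pullback of a general hyperplane section. The \emph{degree} of a divisor $Z$ is $\deg Z=L\cdot Z$, and the degree of a rational function is that of its divisor of poles.

\begin{define}[Total residue]\label{DEF:res}
The \emph{total residue} of $\cF$ on $X$ is the integer $\beta=-N_\cF^2$. We also put
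\[\nu=N_\cF\cdot L,\qquad \tau=K_\cF\cdot L+L^2.\]
\end{define}

The integer $\tau\geq0$ is the number of tangencies of $\cF$ with $L$. The name of $\beta$ comes from the Baum--Bott formula: when no eigenvalue is zero, $\beta$ is the sum over the singular points of the local residues $-(\lambda_1+\lambda_2)^2/(\lambda_1\lambda_2)$. All three integers can be computed. If $X_0=\bP^2$, then
\begin{equation}\label{EQ:plane}
\tau=d,\qquad\nu=d+2,\qquad\beta=\sum_j\mu_j^2-(d+2)^2,
\end{equation}
where $\mu_j$ is the order to which the pullback of $\omega_0$ vanishes on the exceptional curve of the $j$th blowup.

\subsection{Residues of fibers}
For the rest of this section we assume that $D$ has a first integral.

\begin{lemma}\label{LM:fibration}
There is a morphism $f\colon X\to B$ with connected fibers onto a smooth projective curve such that the nonconstant functions on $B$ are first integrals. In suitable local analytic coordinates, $f$ is $u^a$ at a regular point of $\cF$ and $u^av^{a'}$ at a singular point, with $a,a'\geq1$.
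\end{lemma}
\begin{proof}
The level curves of a first integral are invariant, and all of them pass through any point of indeterminacy. Since at most two invariant branches pass through a point of $X$, a first integral is a morphism $X\to\bP^1$. Let $f$ be its Stein factorization. At each point the fiber of $f$ has one smooth branch or two smooth transversal branches. After a unit is absorbed into $u$, this gives $f=u^a$ or $f=u^av^{a'}$. The foliation is then defined by $du$ or by $av\,du+a'u\,dv$, respectively.
\end{proof}

Let $g$ be the genus of $B$, let $F$ be the numerical class of a fiber, and put $n=L\cdot F>0$. For $b\in B$ we write the fiber and the reduced fiber as
\[F_b=\sum_im_iC_i,\qquad Z_b=\sum_iC_i,\]
and we give $C_i$ the weight $n_i=m_i\deg C_i$. The weights in each fiber add up to $n$.

\begin{define}[Residue of a fiber]
The \emph{residue} of $F_b$ is $\beta_b=-Z_b^2$. Its \emph{mean} and its (unnormalized) \emph{variance} are
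\[r_b=\frac1n\sum_i\frac{n_i}{m_i}=\frac{\deg Z_b}{n},\qquad
v_b=\sum_in_i\Bigl(\frac1{m_i}-r_b\Bigr)^2.\]
\end{define}

All but finitely many fibers are reduced, and for these $\beta_b=v_b=0$ and $r_b=1$. We shall use the Hodge index theorem in the following form: on a smooth projective surface fibered over a curve, the intersection form is negative semidefinite on the real divisors orthogonal to a fiber. In particular $\beta_b\geq0$. The second identity below is a form of the classical formula of Darboux.

\begin{lemma}\label{LM:darboux}
We have
\[\beta=\sum_b\beta_b\qquad\text{and}\qquad\frac{\nu}{n}=2-2g-\sum_b(1-r_b).\]
\end{lemma}
\begin{proof}
Let $\eta$ be a nonzero rational $1$-form on $B$, of order $o_b$ at $b$. Then $f^*\eta$ defines $\cF$. Its divisor is supported on fibers, and by Lemma~\ref{LM:fibration} its order along $C_i\subset F_b$ is $m_io_b+m_i-1$. So, numerically,
\[N_\cF\equiv(2-2g)F-\sum_b(F_b-Z_b).\]
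Squaring gives the first identity, because distinct fibers are disjoint and $F$ is orthogonal to their components. Intersecting with $L$ gives the second.
\end{proof}

\subsection{The variance inequality}
Since the weights add up to $n$, one might expect $v_b$ to grow with $n$. In fact it is bounded independently of $n$.

\begin{prop}\label{PROP:variance}
If $\beta_b=0$, then $v_b=0$. Moreover,
\begin{equation}\label{EQ:variance}
\sum_{\beta_b>0}\frac{v_b}{\beta_b}\ \leq\ K_\cF\cdot L+\frac{L^2}{n}\ \leq\ \tau.
\end{equation}
Consequently $\sum_b\sqrt{v_b}\leq\sqrt{\tau\beta}$ and $\sum_bv_b\leq\tau\beta$.
\end{prop}
\begin{proof}
Let $\Sigma\subset B$ be the finite set of critical values of $f$. By Bertini's theorem we may take $L$ smooth, irreducible, disjoint from the singular points of $\cF$, and transversal to $Z_b$ for all $b\in\Sigma$. The map $L\to B$ has degree $n$.

Choose a finite Galois cover $B'\to B$, of degree $M$, with two properties. First, its function field contains a Galois closure of $\bC(L)$ over $\bC(B)$. Second, its ramification index $\ell_b$ over each $b\in\Sigma$ is divisible by all multiplicities in $F_b$. The second property is obtained by adjoining roots of local parameters. Let $X'$ be the normalization of $X\times_BB'$, with projections $\pi\colon X'\to X$ and $f'\colon X'\to B'$. It is irreducible because the general fiber of $f$ is, and $\pi$ is finite of degree $M$.

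Near a regular point of $\cF$ we have coordinates $(u,v)$ with $f=u^m$. The cover is locally $w\mapsto w^\ell$ with $m\mid\ell$. The normalization of $u^m=w^\ell$ consists of the $m$ sheets
\begin{equation}\label{EQ:sheet}
u=\zeta w^{\ell/m},\qquad\zeta^m=1,
\end{equation}
each with coordinates $(w,v)$. Thus, above the regular points, $X'$ is smooth and $f'$ is a submersion. The natural map $\pi^*K_\cF\to\Omega^1_{X'/B'}$ is an isomorphism there, since $dv$ generates both sides. We now resolve the singular points of $X'$ and keep the notation. This changes nothing near $\pi^{-1}(L)$.

By the first property of $B'$, we have $\pi^*L=S_1+\dots+S_n$ with distinct sections $S_j$ of $f'$. The normal bundle of a section is the restriction of the relative tangent bundle, so $S_j^2=-\pi^*K_\cF\cdot S_j$. Hence $\sum_jS_j^2=-MK_\cF\cdot L$, while $(\sum_jS_j)^2=ML^2$. Summing over ordered pairs, we obtain
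\begin{equation}\label{EQ:pairs}
-\sum_{j,j'}(S_j-S_{j'})^2=2M\,(nK_\cF\cdot L+L^2).
\end{equation}

For $c\in B'$ above $b\in\Sigma$, let $V_c$ be the part of $\pi^*Z_b$ supported on $f'^{-1}(c)$. The map $\pi$ has degree $\ell_b$ from a neighborhood of this fiber to a neighborhood of $F_b$. So $\pi_*V_c=\ell_bZ_b$, and
\begin{equation}\label{EQ:Vsquare}
V_c^2=V_c\cdot\pi^*Z_b=-\ell_b\beta_b.
\end{equation}
If $\pi(S_j(c))$ lies on $C_i$, then $S_j\cdot V_c=\ell_b/m_i$ by~\eqref{EQ:sheet}, since $u$ is a local equation of $Z_b$ and $w$ is a parameter on $S_j$. This happens for exactly $n_i$ indices $j$. Indeed, $L$ meets $C_i$ in $\deg C_i$ points, and above each of them the preimage of $L$ has one branch in each of the $m_i$ sheets~\eqref{EQ:sheet}. Therefore
\begin{equation}\label{EQ:spread}
\sum_{j,j'}\bigl((S_j-S_{j'})\cdot V_c\bigr)^2
=\ell_b^2\sum_{i,i'}n_in_{i'}\Bigl(\frac1{m_i}-\frac1{m_{i'}}\Bigr)^2
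=2n\ell_b^2v_b.
\end{equation}

The divisors $S_j-S_{j'}$ and $V_c$ are orthogonal to a fiber of $f'$, so the intersection form is negative semidefinite on their span. If $\beta_b=0$, then $V_c$ is in the kernel of this form by~\eqref{EQ:Vsquare}, and~\eqref{EQ:spread} gives $v_b=0$. The $V_c$ are pairwise orthogonal, so Bessel's inequality gives, for every pair $j,j'$,
\[\sum_{\beta_b>0}\ \sum_{c\mapsto b}\frac{\bigl((S_j-S_{j'})\cdot V_c\bigr)^2}{\ell_b\beta_b}\leq-(S_j-S_{j'})^2.\]
There are $M/\ell_b$ points $c$ above $b$. Summing over $j,j'$ and using~\eqref{EQ:pairs} and~\eqref{EQ:spread}, we find
\[2nM\sum_{\beta_b>0}\frac{v_b}{\beta_b}\leq2M\,(nK_\cF\cdot L+L^2).\]
This proves~\eqref{EQ:variance}. Finally, the Cauchy--Schwarz inequality and Lemma~\ref{LM:darboux} give $\sum_bv_b\leq(\sum_b\sqrt{v_b})^2\leq\tau\sum_b\beta_b=\tau\beta$.
\end{proof}

\begin{example}
Let $D=2tD_t-xD_x$ on $X_0=\bP^2$, so that $f=tx^2$, $d=1$ and $n=3$. Six blowups are needed, with $\mu_j=1,1,2,1,1,2$, and~\eqref{EQ:plane} gives $\beta=3$. The fibers $F_0$ and $F_\infty$ are chains with multiplicities $(1,2,1)$ and $(1,2,3,1)$. Their residues are $1$ and $2$. One finds $v_0=1/6$ and $v_\infty=0$, so~\eqref{EQ:variance} reads $1/6\leq1/3\leq1$.
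\end{example}

\section{Closed differentials}\label{SECT:closed}
In this section we describe the differentials that account for first integrals of large degree, and we show how to recognize them.

\begin{define}
A nonzero rational $1$-form $\theta$ on a smooth projective variety is of \emph{multiplicative type} if $\theta=c\,dh/h$ for a constant $c$ and a rational function $h$. It is of \emph{elliptic type} if it is the pullback of a regular differential on an elliptic curve under a rational map. In either case we call $\theta$ \emph{special}.
\end{define}

Special forms are closed. They remain special under dominant pullback and under multiplication by nonzero constants. For curves, the following is a consequence of known results. We give the proof in the Appendix.

\begin{prop}\label{PROP:curve}
Given a smooth projective curve over $k$ and a nonzero rational $1$-form on it, one can decide whether the form is of multiplicative type, and whether it is of elliptic type.
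\end{prop}

\begin{lemma}\label{LM:surface}
Given a smooth projective surface $Y$ over $k$ and a nonzero closed rational $1$-form $\theta$ on $Y$, one can decide whether $\theta$ is special.
\end{lemma}
\begin{proof}
Let $Z$ be the polar curve of $\theta$, which may be empty. Find a smooth hyperplane section $\Gamma$ that meets $Z$ transversally at smooth points and satisfies $\theta|_\Gamma\neq0$. By the Zariski--Lefschetz theorem~\cite[Part II]{GoM}, the map $\pi_1(\Gamma\setminus Z)\to\pi_1(Y\setminus Z)$ is surjective. So $\theta$ and $\theta|_\Gamma$ have the same periods.

We claim that $\theta$ is of multiplicative type if and only if its poles are simple and $\theta|_\Gamma$ is of multiplicative type. Necessity is clear. Conversely, if $\theta|_\Gamma=c\,dh_0/h_0$, then the periods lie in $2\pi ic\,\bZ$, and $h=\exp(c^{-1}\int\theta)$ is holomorphic on $Y\setminus Z$. Near a smooth point of $Z=\{u=0\}$, a closed form with a simple pole is a constant multiple of $du/u$ plus a holomorphic form. Hence $h$ is meromorphic there. It extends meromorphically over the finitely many remaining points by Levi's theorem, and is therefore rational.

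Similarly, $\theta$ is of elliptic type if and only if it is regular and $\theta|_\Gamma$ is of elliptic type. Necessity holds because a rational map from $Y$ to an elliptic curve is a morphism. Conversely, under these conditions the periods lie in a lattice $\Lambda\subset\bC$, and $\int\theta$ defines a morphism $Y\to\bC/\Lambda$. Proposition~\ref{PROP:curve} completes the proof.
\end{proof}

\begin{lemma}\label{LM:flat}
Let $B$ be a smooth projective curve of genus $g$, and let $z$ be a nonconstant function on $B$. For $b\in B$ let $\varepsilon_b\in\{0,\frac16,\frac14,\frac13,\frac12,1\}$, with $\varepsilon_b=1$ for almost all $b$ and
\[\sum_b(1-\varepsilon_b)=2-2g.\]
Then there is an $a\in\bC(B)$ such that $a\,(dz)^{12}$ has order $12(\varepsilon_b-1)$ at every $b$. The form $a^{1/12}dz$ is special on the curve with function field $\bC(B)(a^{1/12})$.
\end{lemma}
\begin{proof}
The left side is nonnegative, so $g\leq1$. If $g=1$, then all $\varepsilon_b$ equal $1$, and we take the twelfth power of a regular differential. If $g=0$, the prescribed divisor is integral of degree $-24$, so $a$ exists.

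The order of $a$ at $b$ is congruent to $12\varepsilon_b$ modulo $12$. Hence the ramification index $\ell$ above $b$ is $1/\varepsilon_b$ if $\varepsilon_b\neq0$, and $1$ otherwise. The order of $a^{1/12}dz$ above $b$ is $\ell\varepsilon_b-1$, which is $0$ or $-1$. A form with no zeros and at most simple poles is either regular on a curve of genus one, or has exactly two poles on a curve of genus zero. In both cases it is special.
\end{proof}

\section{First integrals}\label{SECT:integrals}
We keep the notation of Section~\ref{SUBSECT:total}. Let $\gamma$ be the genus of $L$, and let $p$ be the degree of the polar part of $\dv\omega$. Put
\[N_1=(\gamma+1)\,(84|\nu|+1764\,\tau\beta),\qquad N_2=12p+2016\,\tau\beta.\]
If $X_0=\bP^2$ and $\omega=Q\,dt-P\,dx$ with $P,Q$ coprime polynomials, then $\gamma=0$ and $p=d+2$. By~\eqref{EQ:plane}, these are the bounds stated in the Introduction.

\subsection{Degrees of first integrals}
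\begin{theorem}\label{THM:bound}
If $D$ has a first integral, then $\beta\geq0$ and at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a first integral of degree at most $N_1$.
\item[(ii)] There is a nonzero rational function $R$ on $X$, of degree at most $N_2$, such that $R^{1/12}\omega$ is special on the cover obtained by adjoining $R^{1/12}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{LM:darboux} gives $\beta\geq0$. Since $0<r_b\leq1$, we can choose for each $b$ a positive integer $e_b$ that minimizes $|r_b-1/e_b|$. Almost all $e_b$ equal $1$. For every multiplicity $m_i$ in $F_b$ we have $|r_b-1/e_b|\leq|r_b-1/m_i|$, and so $|1/m_i-1/e_b|\leq2|1/m_i-r_b|$. It follows that
\begin{equation}\label{EQ:nearest}
n\Bigl(r_b-\frac1{e_b}\Bigr)^2\leq v_b,\qquad
\sum_in_i\Bigl(\frac1{m_i}-\frac1{e_b}\Bigr)^2\leq4v_b.
\end{equation}
Put
\[\chi=2-2g-\sum_b\Bigl(1-\frac1{e_b}\Bigr).\]
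By Lemma~\ref{LM:darboux}, the first inequality in~\eqref{EQ:nearest} and Proposition~\ref{PROP:variance},
\[|\chi|\leq\frac{|\nu|}{n}+\sum_b\sqrt{\frac{v_b}{n}}\leq\frac{|\nu|}{n}+\sqrt{\frac{\tau\beta}{n}}.\]

Suppose first that $|\chi|\geq1/42$. Then
\[n\leq42|\nu|+42\sqrt{\tau\beta n}\leq42|\nu|+882\,\tau\beta+\frac n2,\]
so $n\leq84|\nu|+1764\,\tau\beta$. Since $L$ dominates $B$, we have $g\leq\gamma$. By the Riemann--Roch theorem, $B$ has a nonconstant function with at most $\gamma+1$ poles, counted with multiplicity. This function satisfies~(i).

Suppose now that $|\chi|<1/42$. By Hurwitz's classical computation, a negative value of $\chi$ is at most $-1/42$, so $\chi\geq0$. We list the $e_b$ that exceed $1$. If $\chi=0$, then either $g=1$ and the list is empty, or $g=0$ and the list is
\[(2,2,2,2),\quad(3,3,3),\quad(2,4,4)\quad\text{or}\quad(2,3,6).\]
If $\chi>0$, then $g=0$. Lists with at most one entry give $\chi>1$, and the lists $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ give $\chi\geq1/30$. There remain $(e,e')$, with $\chi=1/e+1/e'$, and $(2,2,e)$, with $\chi=1/e$. In these two cases $e,e'>42$.

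Define $\varepsilon_b=1/e_b$ if $e_b\leq6$, and $\varepsilon_b=0$ otherwise. In each case the $\varepsilon_b$ satisfy the hypothesis of Lemma~\ref{LM:flat}. Take $a$ and $z$ as in that lemma and regard them as functions on $X$. Since $z$ is a first integral, $dz/\omega$ is a rational function. Put $R=a\,(dz/\omega)^{12}$. Then $R^{1/12}\omega=a^{1/12}dz$ is special.

It remains to bound the degree of $R$. Pulling back $a\,(dz)^{12}$ by the local forms $f=u^{m_i}$ gives
\[\dv R+12\dv\omega=12W,\qquad W=\sum_b\ \sum_{C_i\subset F_b}(\varepsilon_bm_i-1)\,C_i.\]
A fiber with $\varepsilon_b=0$ contributes only negative coefficients to $W$. If $e_b\leq6$, then $|1/m_i-1/e_b|$ is either zero or at least $1/42$. So~\eqref{EQ:nearest} gives
\[\sum_i|\varepsilon_bm_i-1|\deg C_i
=\sum_in_i\Bigl|\frac1{e_b}-\frac1{m_i}\Bigr|
\leq42\sum_in_i\Bigl(\frac1{e_b}-\frac1{m_i}\Bigr)^2\leq168\,v_b.\]
By Proposition~\ref{PROP:variance}, the positive part of $W$ has degree at most $168\,\tau\beta$. The divisor of zeros of $R$ therefore has degree at most $12\cdot168\,\tau\beta+12p=N_2$. The divisor of poles has the same degree, which proves~(ii).
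\end{proof}

\begin{example}
Alternative~(ii) cannot be omitted. Let $E$ be the elliptic curve $y^2=x^3-1$, and let $\theta_1,\theta_2$ be the pullbacks of $dx/y$ to $X_0=E\times E$ by the two projections. The form $\omega=\theta_1-\lambda\theta_2$ has no zeros, so $\nu=\beta=0$ for every $\lambda$. It has a first integral exactly when $\lambda\in\bQ(\sqrt{-3})$. The leaves are then cosets of elliptic curves, whose degrees are unbounded as $\lambda$ varies. The plane examples of Lins Neto~\cite{LinsNeto} are birational to finite quotients of such foliations.
\end{example}

\subsection{Existence of first integrals}
Let $\cR_N$ be the set of quotients of two nonzero elements of $H^0(X_0,\mathcal{O}(N))$. These sets increase with $N$, and a quotient of two elements of $\cR_N$ lies in $\cR_{2N}$.

\begin{lemma}\label{LM:search}
Every nonzero rational function of degree at most $N$ lies in $\cR_N$. For a given $N$, one can decide whether $\cR_N$ contains a first integral, and whether it contains a solution $R$ of
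\begin{equation}\label{EQ:factor}
dR\wedge\omega+12R\,d\omega=0.
\end{equation}
The answers are the same over $k$ and over $\bC$, and a solution over $k$ can be found when one exists.
\end{lemma}
\begin{proof}
Let $h$ have polar divisor $Z$ on $X_0$, of degree $\delta\leq N$. Take a finite linear projection $\rho\colon X_0\to\bP^2$. The divisor $\rho_*Z$ is defined by a form $G$ of degree $\delta$, and $\rho^*\rho_*Z\geq Z$. So $h\rho^*G$ is a regular section of $\mathcal{O}(\delta)$, and $h\in\cR_\delta$.

For the other assertions, write the two sections with undetermined coefficients in a basis of $H^0(X_0,\mathcal{O}(N))$. Each question becomes a finite system of polynomial equations and inequations over $k$, to which elimination and the Nullstellensatz apply.
\end{proof}

Equation~\eqref{EQ:factor} says that $R^{1/12}\omega$ is closed. We can now solve the problem stated in the Introduction.

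\begin{theorem}\label{THM:decide}
There is an algorithm that, given a function field $\cK$ of transcendence degree two over $k$ and a nonzero $k$-derivation $D$ of $\cK$, decides whether $D$ has a first integral and computes one if it does.
\end{theorem}
\begin{proof}
The algorithm is as follows.
\begin{enumerate}
\item Compute a smooth projective model $X_0$ by resolution of singularities (for $\cK=k(t,x)$, take $\bP^2$). Compute $X$, $\beta$, $N_1$ and $N_2$. If $\beta<0$, answer no.
\item If $\cR_N$ contains a first integral for $N=\max(N_1,2N_2)$, return it.
\item Look for $R\in\cR_{N_2}$ satisfying~\eqref{EQ:factor}. If there is none, answer no.
\item Apply Lemma~\ref{LM:surface} to $\theta=R^{1/12}\omega$ on a smooth projective model of $\cK(R^{1/12})$. If $\theta$ is not special, answer no. Otherwise search $\cR_N$ for increasing $N$ until a first integral is found.
\end{enumerate}

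We first show that the last search ends. If $\theta$ is special, there is a nonconstant function $h$, algebraic over $\bC(X)$, with $dh\wedge\omega=0$. Then $D(h)=0$ for the unique extension of $D$. Applying $D$ to the monic minimal equation of $h$ shows that $D$ annihilates its coefficients, and these are not all in $\bC$. So there is a first integral over $\bC$, and by Lemma~\ref{LM:search} there is one over $k$.

It remains to show that the answer no is never given when a first integral exists. Suppose that one exists. Then $\beta\geq0$. If step~2 finds nothing, Theorem~\ref{THM:bound} provides an $R_0\in\cR_{N_2}$, over $\bC$, such that $R_0^{1/12}\omega$ is special. This $R_0$ satisfies~\eqref{EQ:factor}, so step~3 finds some solution $R$. Comparing the two equations gives $d(R/R_0)\wedge\omega=0$. Since $R/R_0\in\cR_{2N_2}$ and step~2 found nothing, $R/R_0$ is a constant. Hence $\theta$ is special, and step~4 returns a first integral.
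\end{proof}

\begin{remark}
Let $\Phi(t,x,x')=0$ be an irreducible algebraic differential equation of the first order, of any degree in $x'$. Apply Theorem~\ref{THM:decide} to the function field of the surface $\Phi=0$, with $D(t)=1$ and $D(x)=x'$. This decides whether the general solution of the equation is algebraic.

If $\cK=k(t,x)$ and a first integral exists, then $B=\bP^1$, and a first integral $z$ of least degree generates the field of constants. In that case $\cK$ is the function field of a curve over $k(z)$. Integration and telescoping with respect to $D$ then become the problems for algebraic functions treated in~\cite{Trager,CKS}.
\end{remark}

Because $k$ may contain transcendental parameters, the result extends to more variables.

\begin{theorem}\label{THM:pfaff}
Let $\omega=\sum_{j=1}^mP_j\,dx_j$ be a nonzero polynomial $1$-form over $k$ with $m\geq2$ and $\omega\wedge d\omega=0$. One can decide whether there is a nonconstant $h\in k(x_1,\dots,x_m)$ with $dh\wedge\omega=0$.
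\end{theorem}
\begin{proof}
After an affine change of coordinates we may assume that $P_1(0)\neq0$. Put $s=x_2$, $c_j=x_j/s$ for $j\geq3$, and $k_1=k(c_3,\dots,c_m)$. Then $k(x_1,\dots,x_m)=k_1(x_1,s)$. Let $\omega_1$ be the form in $x_1,s$ obtained from $\omega$ by treating the $c_j$ as constants. We claim that $h$ exists if and only if $\omega_1$ has a first integral over $\overline{k_1}$, which Theorem~\ref{THM:decide} decides.

If $h$ exists, then $\partial h/\partial x_1\neq0$ because $P_1\neq0$. So $h\notin k_1$, and $h$ is a first integral of $\omega_1$.

Conversely, let $h_1$ be a first integral of $\omega_1$. Passing to a coefficient of its minimal polynomial, we may assume that $h_1\in k_1(x_1,s)$. The line $s=0$ is not invariant, so $H(x_1)=h_1(x_1,0)$ is defined and is not in $k_1$. By the Frobenius theorem there is a $\varphi\in k[[x_1,\dots,x_m]]$ with $d\varphi\wedge\omega=0$ and $\varphi(x_1,0,\dots,0)=x_1$. Our substitution embeds this power series ring in $k_1[[x_1,s]]=k_1[[\varphi,s]]$. In the coordinates $(\varphi,s)$ the function $h_1$ is independent of $s$, and so $h_1=H(\varphi)$. Thus $\varphi$ is algebraic over $k(x_1,\dots,x_m)$. The derivations $P_1D_{x_j}-P_jD_{x_1}$ annihilate $\varphi$, and hence the coefficients of its minimal polynomial. One of these coefficients is nonconstant and can be taken as $h$.
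\end{proof}

\begin{remark}
We make no claim about the complexity of step~4. Nor do we bound the degree of an invariant curve when there is no first integral, as asked in~\cite{PrelleSinger}. The proof of Proposition~\ref{PROP:variance} needs the fibration.
\end{remark}

\section*{Appendix}
Here we prove Proposition~\ref{PROP:curve}. The first half of the argument is Risch's~\cite{Risch}, see also~\cite{Trager}. The second half rests on two published theorems.
\begin{enumerate}
\item[(a)] The Tate conjecture for divisors holds for a product of two curves over a finitely generated field of characteristic zero. This follows from Faltings's theorem on homomorphisms of abelian varieties~\cite[Chapter VI]{FW}.
\item[(b)] There is an algorithm that computes the rank of the geometric N\'eron--Severi group of a smooth projective variety over such a field, provided the Tate conjecture for divisors holds for that variety~\cite[Sections 7 and 8]{PTvL}.
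\end{enumerate}

\noindent\underline{\emph{Proof of Proposition~\ref{PROP:curve}.}}
Let $\theta$ be the given form on the curve $\Gamma$, and let $J$ be the Jacobian of $\Gamma$.

A form of multiplicative type has at least one pole, its poles are simple, and the ratios of its residues are rational. If these conditions hold, scale $\theta$ so that its residues are integers with greatest common divisor $1$, and let $\Delta$ be the divisor of residues. If $\theta=c\,dh/h$, then $\dv h=c^{-1}\Delta$. So $c^{-1}$ is an integer and the class of $\Delta$ in $J$ is torsion.

One can decide whether this class is torsion. Good reduction to a finite field is injective on torsion prime to the characteristic, so two reductions in different characteristics bound the possible order. The Riemann--Roch spaces of the finitely many candidate multiples of $\Delta$ can then be computed. If the order is $N$ and $\dv h_1=N\Delta$, then $\theta$ is of multiplicative type if and only if $N\theta=dh_1/h_1$.

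A form of elliptic type is regular, so for the second question we may view $\theta$ as an invariant form on $J$. The N\'eron--Severi group of $\Gamma\times\Gamma$ is $\bZ^2\oplus\End(J)$. By~(a) and~(b) we can therefore compute the rank of $\End(J)$. Enumerate the curves on $\Gamma\times\Gamma$ and compute the matrices by which they act, as correspondences, on $H^0(\Gamma,\Omega^1)$. The action of $\End(J)$ on this space is faithful. So we may stop when the $\bQ$-span of the matrices has dimension equal to the known rank, and this span is then $\End(J)\otimes\bQ$.

By linear algebra over $\bQ$, compute
\[I=\{\alpha\in\End(J)\otimes\bQ\mid\alpha^*\theta=0\}.\]
Every abelian subvariety of $J$ is the image of an endomorphism. Hence the sum $A$ of the images of the elements of $I$ is the largest abelian subvariety on which $\theta$ vanishes. Its codimension is the dimension of $\bigcap_{\alpha\in I}\ker\alpha^*$ in $H^0(\Gamma,\Omega^1)$, which we can compute. Every map from $\Gamma$ to an elliptic curve factors through $J$. So $\theta$ is of elliptic type if and only if $A$ has codimension one.

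Neither test changes when $k$ is extended to $\bC$. \hfill$\Box$

\end{document}
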